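# A Near-Optimal Proximity Bound for Integer Programs with Few Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a linear program $\max\{c^\top x: Ax=b,\ l\le x\le u\}$ with an integral $m\times n$ matrix $A$ and integral variable bounds, and require some or all of the variables to be integers. The argument of Cook, Gerards, Schrijver, and Tardos places an optimal solution within $\ell_\infty$-distance $n\Delta$ of any optimal vertex of the relaxation, where $\Delta$ is the largest absolute $m\times m$ minor of $A$. We show that the number of variables can be replaced by the number of equations: the distance is $O(m\Delta\log^9(2m\Delta))$. For mixed-integer programs this is optimal in both $m$ and $\Delta$, up to the logarithmic factor. We also obtain a bound in terms of the largest entry of a circuit of $A$, whose dependence on $m$ is optimal up to logarithms even for pure integer programs with integral data.

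## 1 Introduction.

Let $A\in\mathbb Z^{m\times n}$ have rank $m$, where $1\le m<n$. Let $b\in\mathbb R^m$, $c\in\mathbb R^n$, and $J\subseteq[n]$, and let $l,u$ be vectors whose entries are integers or infinite. We compare the programs
$$\mathrm{LP}:\ \max\{c^\top x: Ax=b,\ l\le x\le u\},$$
$$\mathrm{MIP}:\ \max\{c^\top x: Ax=b,\ l\le x\le u,\ x_j\in\mathbb Z\ \text{ for all } j\in J\}.$$
The *proximity* problem asks for the distance from an optimal vertex of LP to a nearest optimal solution of MIP. Bounds on this distance limit the search space of enumeration and dynamic programming algorithms [6]. The classical bound reads as follows.

**Theorem 1 (Cook, Gerards, Schrijver, and Tardos [4]).** *Let $G$ be an integral matrix with $n$ columns whose subdeterminants are at most $D$ in absolute value. Suppose that $\max\{c^\top x:Gx\le b\}$ and its integer version have optimal solutions. Then every optimal solution of the former is within $\ell_\infty$-distance $nD$ of an optimal solution of the latter.*

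Write $\Delta$ for the largest absolute $m\times m$ minor of $A$. A *circuit* is a primitive integer vector of inclusion-minimal support in $\ker A\setminus\{0\}$. Let $\kappa$ be the largest absolute entry of a circuit. Circuits have at most $m+1$ nonzero entries, and $\kappa\le\Delta$ by Cramer's rule. The proof of Theorem 1 writes the difference of two solutions as a combination of at most $n$ circuits with coefficients below one. For LP and MIP it therefore gives $n\kappa\le n\Delta$.

For integral right-hand sides, Celaya, Kuhlmann, Paat, and Weismantel lowered the factor $n$ in Theorem 1 to $n/2$, and later to $(4n+2)/9$ [2,3]. A second line of work removes $n$ at the price of a dependence on $m$.

If the variables have only lower bounds, some optimal solution has small support, and the argument of Cook et al. can be applied to this support [10]. In that setting Kuhlmann and Xu recently found the sharp bound $\Delta-1$ for $m=2$ [9].

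With two-sided bounds, two optimal solutions may differ in many more than $m$ coordinates, and much less is known. The method of Eisenbrand and Weismantel [6] gives $m(2m+1)^m\Delta$ (see [9]). Lee, Paat, Stallknecht, and Xu [11] obtained polynomial bounds by counting the distinct columns of $A$. With the recent count $O(m^2\Delta)$ of [13], this approach gives $O(m^2\Delta^2)$ in the $\ell_\infty$-norm and $O(m^3\Delta^2)$ in the $\ell_1$-norm.

Our main result is nearly linear in both $m$ and $\Delta$. Throughout, $\log$ has base 2 and
$$h:=C\,(m+\log\Delta)\,\log^8\!\big(2\kappa(m+\log\Delta)\big),$$
where $C$ is an absolute constant. One can take $C=2^{62}$; we have optimized neither $C$ nor the exponent 8.

**Theorem 2.** *Let $x^*$ be an optimal vertex of LP, and suppose that MIP has an optimal solution. Then MIP has an optimal solution $z^*$ such that $x^*-z^*$ is a nonnegative combination of circuits with coefficient sum less than $4h$. In particular,*
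$$\|x^*-z^*\|_\infty<4h\kappa=O\big(m\Delta\log^9(2m\Delta)\big),\qquad \|x^*-z^*\|_1=O\big(m^2\Delta\log^9(2m\Delta)\big).$$

Adding continuous slack variables gives a statement about optimal vertices in the setting of Theorem 1. The bound $nD$ can be replaced by $O(mD\log^9(2mD))$, where $m$ counts only those inequalities that are not integral bounds on a single variable.

Both forms of the $\ell_\infty$-bound are best possible up to logarithmic factors.

**Theorem 3.** *Let $m\ge2$.*

1. *For every integer $\Delta\ge 1$ and every $\varepsilon\in(0,1)$, there is a feasible MIP with $m$ equations and largest minor $\Delta$ such that all its feasible points are at $\ell_\infty$-distance at least $(1-\varepsilon)(m-1)\Delta$ from the optimal vertex of LP.*
2. *There is a feasible instance with $m$ equations, $J=[n]$, $b=0$, $\kappa\le2$, and $\Delta\le2^m$ in which this distance is at least $m-1$.*

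For pure integer programs with integral $b$, proximity is expected to be bounded by $\Delta$ alone, with no dependence on $m$ [2,9]. We do not prove this. Part 2 of Theorem 3 shows that no bound in terms of $\kappa$ alone can hold.

Theorem 2 follows from a statement about packing circuits: a fractional packing of sufficiently large weight forces an integral kernel vector within the same capacities.

**Theorem 4.** *Let $v\in\mathbb Z^n_{\ge0}$. Let $g^1,\dots,g^k$ be nonnegative circuits, and let $\lambda_1,\dots,\lambda_k\ge0$ satisfy $\sum_j\lambda_jg^j\le v$ and $\sum_j\lambda_j\ge h$. Then there is a nonzero $y\in\mathbb Z^n$ with $Ay=0$ and $0\le y\le v$.*

This also bounds the *Graver basis* of $A$, which consists of the nonzero integer kernel vectors that are not a sum of two nonzero sign-compatible integer kernel vectors.

**Corollary 5.** *Whenever a Graver basis element $g$ of $A$ is written as a nonnegative combination of circuits conformal to $g$, the coefficient sum is less than $2h+1$. Hence $\|g\|_\infty<(2h+1)\kappa$.*

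Henk, Kuhlmann, and Weismantel conjectured a bound of $1$ for the coefficient sum of some conformal representation by suitably scaled circuits [8]. That conjecture fails for $m=2$ [9]. Corollary 5 shows that it never fails by more than a factor nearly linear in $m+\log\Delta$.

The proof of Theorem 4 starts from a random sum of circuits. This is an integer kernel vector, but it may exceed the capacities. We repair it in three steps.

- In Section 3 we show that a random set of columns can be moved into an independent, slightly denser random set without changing its sum, provided its elements are "absorbed" in a sense defined below.
- In Section 4 an entropy argument shows that absorption can be arranged after discarding half of the packing.
- In Section 5 we cut the random kernel vector into such sets and move them to disjoint places.

Section 2 derives Theorem 2 and Corollary 5, and Section 6 proves Theorem 3.

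The resampling step in Section 3 is modelled on the Bayesian proof by Mossel, Niles-Weed, Sun, and Zadik [12] of the spread lemma of Alweiss, Lovett, Wu, and Zhang [1]. Section 4 borrows from the greedy algorithm for matroids and from boosting.

### 1.1 Preliminaries and notation.

A vector $y$ is *conformal* to $x$ if $x_iy_i>0$ whenever $y_i\ne0$. We use the standard fact that each $x\in\ker A$ is a nonnegative combination of circuits conformal to $x$. Changing the signs of columns does not affect $\Delta$, $\kappa$, or $h$.

The following setup for Theorem 4 is fixed in Sections 3–5. By scaling the coefficients down, we may assume $\sum_j\lambda_j=h$. Let $E$ consist of $v_i$ copies of the index $i$, for each $i\in[n]$. For a copy $e$ of $i$, put $w_e:=(A_i,1)\in\mathbb Z^{m+1}$, where $A_i$ is the $i$-th column. For $S\subseteq E$ put $w(S):=\sum_{e\in S}w_e$.

Let $L:=(m+1)\kappa$. A *relation* is a nonempty list $B=(B_1,\dots,B_r)$ of at most $L$ elements of $E$, possibly with repetitions, whose columns sum to zero. We call $1,\dots,r$ its *positions*.

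A circuit $g^j$ yields a random relation: list each index $i$ exactly $g^j_i$ times, and replace each occurrence by a uniformly random copy of $i$. Split the weight $\lambda_j$ among the outcomes according to their probabilities. This gives a finite family $\mathcal B$ of relations with weights $\mu_B>0$ such that
$$\sum_{B\in\mathcal B}\mu_B=h,\qquad \sum_{B\in\mathcal B}\mu_B\,|\{j:B_j=e\}|\le1\quad\text{for all }e\in E.\tag{1}$$
To prove Theorem 4, it suffices to find a nonempty *subset* of $E$ whose columns sum to zero.

Set
$$t:=\lceil\log(hL)\rceil+4,\qquad H:=\ln\Delta+(m+1)\ln(2h+1).$$
With $M:=m+\log\Delta$, we have $H\le2tM$ and $t\le(\log C+15)\log(2\kappa M)$. Our choice of $C$ satisfies $C\ge2^{10}(\log C+15)^8$. Therefore
$$h\ge512\,t^7H,\qquad 2^{-t}hL\le\tfrac1{16}.\tag{2}$$

For $a\in[0,1]^E$, write $|a|:=\sum_ea_e$. An *$a$-random set* contains each $e$ independently with probability $a_e$.

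For $\Pi\subseteq E$, let $X_\Pi$ be the random vector $w(S)$, where $S$ is a uniformly random subset of $\Pi$. Let $\delta(\Pi,e)$ be the total variation distance between $X_{\Pi\setminus e}$ and $X_{\Pi\setminus e}+w_e$. Adding independent noise cannot increase this distance, so $\delta(\Pi,e)$ is nonincreasing in $\Pi$.

For an $a$-random set $\Pi$, define
$$\delta_e(a):=\mathbb E\,\delta(\Pi,e),\qquad F(a):=\mathbb E\,\mathrm{Ent}(X_\Pi),$$
where $\mathrm{Ent}$ is Shannon entropy in nats, computed for fixed $\Pi$. Both functions are multilinear in $a$.

We say that $a$ *absorbs* $e$ if $\delta_e(a)\le\frac12$. This property is preserved when $a$ increases.

**Lemma 6.** *If $|a|\le h$, then $F(a)\le H$. Moreover, if $\frac{\partial F}{\partial a_e}(a)\le\frac18$, then $a$ absorbs $e$.*

*Proof.* Choose a basis of columns of $A$ with absolute determinant $\Delta$. By Cramer's rule, every column has coordinates in $[-1,1]$ with respect to this basis. Hence the subset sums of $k$ columns lie in $(2k+1)^m$ translates of the half-open parallelepiped spanned by the basis. Each translate contains $\Delta$ integer points. Counting the last coordinate too, $X_\Pi$ takes at most $\Delta(2|\Pi|+1)^{m+1}$ values. Jensen's inequality gives the first claim.

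For the second claim, let $P$ and $P'$ be the laws of $X_{\Pi\setminus e}$ and $X_{\Pi\setminus e}+w_e$, and let $Q:=(P+P')/2$. Pinsker's inequality gives
$$\mathrm{Ent}(X_{\Pi\cup e})-\mathrm{Ent}(X_{\Pi\setminus e})=\tfrac12D(P\|Q)+\tfrac12D(P'\|Q)\ge\tfrac12\delta(\Pi,e)^2 .$$
Taking expectations yields $\partial F/\partial a_e\ge\delta_e(a)^2/2$. ∎

## 2 From packing circuits to proximity.

*Proof of Theorem 2, assuming Theorem 4.* Among the optimal solutions of MIP that minimize $\|x^*-z^*\|_1$, choose one for which the set
$$Q:=\{i:z^*_i\notin\mathbb Z,\ z_i^*\ne x^*_i\}$$
is smallest.

We claim that the columns indexed by $Q$ are independent. Otherwise there is a nonzero $q\in\ker A$ supported on $Q$. The variables in $Q$ are continuous and the bounds are integral, so $z^*\pm\varepsilon q$ is feasible for small $\varepsilon$. The objective and the distance to $x^*$ are affine in $\varepsilon$ near zero, and so both are constant by the choice of $z^*$. Increasing $\varepsilon$ until a coordinate leaves $Q$ gives a contradiction.

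Thus $|Q|\le m$. The vertex $x^*$ has at most $m$ nonintegral entries, so $d:=x^*-z^*$ has at most $2m$.

After changing signs we may assume $d\ge0$. Write $d=\sum_j\lambda_jg^j$ with nonnegative circuits and nonnegative coefficients, and suppose that $\sum_j\lambda_j\ge2m+2h$. The circuits that use a coordinate with $0<d_i<1$ have total weight at most $2m$. Discard them and halve the other coefficients. Since $d_i/2\le\lfloor d_i\rfloor$ for $d_i\ge1$, Theorem 4 applies with $v=\lfloor d\rfloor$. It gives a nonzero integer kernel vector $y$ with $0\le y\le d$.

Now $x^*-y$ is feasible for LP, so $c^\top y\ge0$. Hence $z^*+y$ is optimal for MIP and closer to $x^*$, a contradiction. We conclude that $\sum_j\lambda_j<2m+2h\le4h$. The norm bounds follow from the triangle inequality and $\kappa\le\Delta$. ∎

*Proof of Corollary 5, assuming Theorem 4.* Assume $g\ge0$ and that the coefficient sum is at least $2h+1$. Pick $i$ with $g_i\ge1$, and obtain $v$ from $g$ by decreasing this entry by one. If $g_i=1$, discard the circuits that use $i$; their total weight is at most one. Halve the remaining coefficients. Theorem 4 gives a nonzero integer kernel vector $y$ with $0\le y\le v$. Then $g=y+(g-y)$ is not in the Graver basis. ∎

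## 3 Moving a random set without changing its sum.

**Lemma 7.** *Let $\pi\in[0,1/(4t^2)]^E$. Suppose that $a\in[0,1]^E$ satisfies $ta\le2\pi$ and absorbs every $e$ with $\pi_e>0$. Let $S$ be $\pi$-random, and let $U$ be $4t^2\pi$-random and independent of $S$. Then, with probability at least $1-(2t+1)2^{-t}|\pi|$, some $S'\subseteq U$ satisfies $w(S')=w(S)$.*

*Proof.* Let $V$ be a $4t\pi$-random set independent of $S$, and put $\Pi:=S\cup V$. To *resample* $S$ means to draw a new set from the conditional law of $S$ given $\Pi$ and $w(S)$. The new set is again $\pi$-random. It lies in $\Pi$ and has the same sum as $S$. We show that resampling is likely to remove any given element.

Fix $e$ with $\pi_e>0$. Put $Y:=w(S\setminus e)$, and let $P$ be the conditional law of $Y$ given $\Pi\setminus e$. Call $e$ *stuck* if
$$P(Y)>2t\,P(Y+w_e).$$
This event depends only on the elements other than $e$.

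Given $\Pi$ with $e\in\Pi$, the odds of $e\in S$ are
$$\frac{\pi_e}{(1-\pi_e)\,4t\pi_e}\le\frac1{2t}.$$
If $e\in S$, conditioning also on $w(S)=Y+w_e$ multiplies these odds by $P(Y)/P(Y+w_e)$. Therefore:

$(\ast)$ *If $e\in S$ is not stuck, it belongs to the resampled set with probability at most $\frac12$.*

Next we prove
$$\Pr[e\text{ is stuck}]\le2^{1-t}.\tag{3}$$
Give each $f\in\Pi\setminus e$ at most one label from $[t]$, independently of the other elements. Each label is chosen with probability $a_f/(2\pi_f)$ if $f\in S$, and with probability $a_f/(8t\pi_f(1-\pi_f))$ if $f\notin S$. This is possible because $ta\le2\pi$.

For every $f\ne e$ and every label $i$, the events "$f\in S$ and $f$ has label $i$" and "$f\notin S$ and $f$ has label $i$" both have probability $a_f/2$. Thus the set $\Pi_i$ of elements with label $i$ is an $a$-random subset of $E\setminus e$.

Condition on $\Pi\setminus e$, on the labels, and on the unlabelled part of $S\setminus e$. The labelled elements then belong to $S$ independently with probability $\frac12$. So the conditional law of $Y$ is a translate of $P_1*\dots*P_t$, where $P_i$ is the law of $X_{\Pi_i}$.

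Put $P_i'(x):=\min\{P_i(x),P_i(x+w_e)\}$ and $P_i'':=P_i-P_i'$. The measure $P_i''$ has mass $\delta(\Pi_i,e)$, and
$$P_1*\dots*P_t=\sum_{i=1}^tP_1''*\dots*P_{i-1}''*P_i'*P_{i+1}*\dots*P_t\ +\ P_1''*\dots*P_t''.$$
At any point $x$, each of the $t$ terms in the sum is at most $(P_1*\dots*P_t)(x+w_e)$. Averaging over everything but $\Pi\setminus e$, we obtain
$$P(x)\le t\,P(x+w_e)+R(x)\quad\text{for all }x,$$
where $R$ is a nonnegative measure of expected mass $\mathbb E\prod_i\delta(\Pi_i,e)$. If $P(x)>2tP(x+w_e)$, then $P(x)\le2R(x)$. Hence
$$\Pr[e\text{ is stuck}]\le2\,\mathbb E\prod_{i=1}^t\delta(\Pi_i,e)\le2\prod_{i=1}^t\mathbb E\,\delta(\Pi_i,e)\le2^{1-t}.$$

The middle inequality is the negative association of balls in bins [5], and it can be checked directly. Fix the labels of all elements except $f$. Giving $f$ the label $i$ multiplies the $i$-th factor by some $1-\gamma_i\in[0,1]$. Since $1-a_f\sum_i\gamma_i\le\prod_i(1-a_f\gamma_i)$, the expectation does not decrease if $f$ receives each of the labels independently. Doing this for one element after another makes the sets $\Pi_i$ independent. This proves (3).

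Now start from $S_0:=S$ and resample $t$ times, using independent $4t\pi$-random sets $V_1,\dots,V_t$. This produces $\pi$-random sets $S_1,\dots,S_t$, all with sum $w(S)$. An element $e$ of $S_t$ outside $V_1\cup\dots\cup V_t$ must belong to all of $S_0,\dots,S_t$. There are two ways in which this can happen.

- At some step, $e$ is present and stuck. By (3), this has probability at most $t\,\pi_e2^{1-t}$.
- The element $e$ lies in $S_0$ and survives all $t$ steps without being stuck. By $(\ast)$, this has probability at most $\pi_e2^{-t}$.

So $S_t\subseteq V_1\cup\dots\cup V_t$, except with probability at most $(2t+1)2^{-t}|\pi|$. This union is independent of $S$ and contains each $e$ independently with probability at most $4t^2\pi_e$. We may therefore couple it to be a subset of $U$. ∎

## 4 Arranging for absorption.

Some columns of a relation are absorbed only by dense random sets, while others are absorbed by very sparse ones. We treat these densities separately, using the set of *scales*
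$$\mathcal S:=\{2^{-k}:0\le k\le\lceil\log L\rceil\},\qquad|\mathcal S|\le t.$$

Call $a\in[0,1]^E$ *stable* if it absorbs every element of its support. Let $\mathrm{cl}(a)$ be the set of elements absorbed by some stable vector $a'$ with $0\le a'\le a$. Any such $a'$ is supported on $\mathrm{cl}(a)$. It follows that

$(\ast\ast)$ *the restriction of $a$ to $\mathrm{cl}(a)$ absorbs every element of $\mathrm{cl}(a)$.*

Call $a$ *free* if $F(a')\ge|a'|/8$ for all $0\le a'\le a$. The free vectors form a compact set that contains $0$ and is closed under decreasing entries. They behave like the independent sets of a matroid with closure operator $\mathrm{cl}$.

**Lemma 8.** *If $a$ is free, $a_e<1$, and $e\notin\mathrm{cl}(a)$, then $a+\eta\mathbf 1_e$ is free for some $\eta>0$.*

*Proof.* Suppose not. For small $\eta>0$, let $a^\eta$ minimize $F(a')-|a'|/8$ over $0\le a'\le a+\eta\mathbf 1_e$. The minimum is negative and $a$ is free, so $a^\eta_e>0$.

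By minimality, $\partial F/\partial a_f\le\frac18$ at $a^\eta$ for every $f$ in the support of $a^\eta$. By Lemma 6, $a^\eta$ is stable and absorbs $e$. Since each $\delta_f$ is continuous, a limit point of $a^\eta$ as $\eta\to0$ is also stable and absorbs $e$. It is at most $a$, which contradicts $e\notin\mathrm{cl}(a)$. ∎

Put $\sigma:=1/(16t^6)$. For $s\in\mathcal S$ and $\mathcal F\subseteq\mathcal B$, an *$s$-selection on $\mathcal F$* assigns a number $p_{B,j}\in[0,s]$ to each position $j$ of each $B\in\mathcal B$. We require that $\sum_jp_{B,j}\le1$ for all $B$, and that $p_{B,j}=0$ for $B\notin\mathcal F$. Define $a(p)$ by
$$a(p)_e:=\sigma\sum_{B}\mu_B\sum_{j:B_j=e}p_{B,j}.$$
By (1), $a(p)_e\le\sigma$ and $|a(p)|\le h$. We say that $p$ *covers* $B$ if fewer than $1/s$ positions $j$ of $B$ satisfy $B_j\notin\mathrm{cl}(a(p))$.

**Lemma 9.** *There is a family $\mathcal F\subseteq\mathcal B$ of weight at least $h/2$ with the following property. For every $s\in\mathcal S$ and every nonempty $\mathcal Z\subseteq\mathcal F$, some $s$-selection on $\mathcal F$ covers at least half of $\mathcal Z$ by weight.*

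*Proof.* Start with $\mathcal F=\mathcal B$. As long as some pair $(s,\mathcal Z)$ violates the property, delete $\mathcal Z$ from $\mathcal F$. It remains to bound the deleted weight.

Fix $s$, and let $\mathcal Z_1,\dots,\mathcal Z_k$ be the families deleted at scale $s$, listed from last to first. We build an $s$-selection $p$ in $k$ steps, starting from $p=0$. In step $i$ we choose the entries belonging to $\mathcal Z_i$. We make their sum as large as possible, subject to $p$ being an $s$-selection and $a(p)$ being free.

Suppose that $B\in\mathcal Z_i$ is not covered after step $i$. We claim that $\sum_jp_{B,j}=1$. At least $1/s$ positions $j$ have $B_j\notin\mathrm{cl}(a(p))$. If the sum were less than one, one of these positions would have $p_{B,j}<s$. Lemma 8 would allow us to increase this entry, contrary to the choice of $p$.

After step $i$, the selection $p$ is supported on $\mathcal Z_1\cup\dots\cup\mathcal Z_i$. All these relations were still present when $\mathcal Z_i$ was deleted. So $p$ covers less than half of $\mathcal Z_i$ by weight, and step $i$ increases $|a(p)|$ by at least $\sigma\mu(\mathcal Z_i)/2$.

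At the end $a(p)$ is free, so $|a(p)|\le8F(a(p))\le8H$ by Lemma 6. Hence $\sum_i\mu(\mathcal Z_i)\le16H/\sigma$. Summing over the scales and using (2), the deleted weight is at most $256\,t^7H\le h/2$. ∎

**Lemma 10.** *Let $\mathcal F$ be as in Lemma 9. For each $s\in\mathcal S$ there are a set $K_s\subseteq E$ and an $s$-selection $p^s$ on $\mathcal F$ such that:*

1. *$p^s_{B,j}=0$ unless $B_j\in K_s$;*
2. *$t\,a(p^s)$ absorbs every element of $K_s$;*
3. *the relations of $\mathcal F$ with at least $1/s$ positions outside $K_s$ have total weight at most $2^{-t}h$.*

*Proof.* Apply Lemma 9 to the relations of $\mathcal F$ not yet covered, $t$ times in succession. If none remain, use the zero selection. This gives $s$-selections $p_1,\dots,p_t$ that together cover all of $\mathcal F$ except for weight at most $2^{-t}h$.

Put $K_s:=\bigcup_i\mathrm{cl}(a(p_i))$. Obtain $p^s$ from the average of $p_1,\dots,p_t$ by setting to zero the entries with $B_j\notin K_s$. Parts 1 and 3 are immediate. The vector $t\,a(p^s)$ dominates the restriction of $a(p_i)$ to $\mathrm{cl}(a(p_i))$ for every $i$, so Part 2 follows from $(\ast\ast)$. ∎

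## 5 Constructing the kernel vector.

*Proof of Theorem 4.* Take $\mathcal F$, $K_s$, and $p^s$ from Lemma 10. Call $B\in\mathcal F$ *regular* if, for every $s\in\mathcal S$, it has fewer than $1/s$ positions outside $K_s$. The irregular relations have total weight at most $t2^{-t}h$.

**Distributing one relation.** Let $B$ be regular. For each position $j$, let $s(j)$ be the smallest scale $s$ with $B_j\in K_s$. It exists because no position lies outside $K_1$.

At most $2/s$ positions have $s(j)=s$. For the smallest scale this holds because $L\le1/s$. For the other scales it holds because these positions lie outside $K_{s/2}$.

Create $4/s$ *bins* of scale $s$ for each $s\in\mathcal S$. For a position $j$ of $B$ and a bin $\beta$ of scale $s$, define
$$q_B(j,\beta):=\frac{p^s_{B,j}}{4t}+\mathbf 1[s(j)=s]\,\frac{s\,r_j}4,\qquad\text{where}\quad r_j:=1-\sum_{s'\in\mathcal S}\frac{p^{s'}_{B,j}}{s't}\in[0,1].$$
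The row sums of $q_B$ equal one, and its column sums are at most $\frac1{4t}+\frac12\le1$. For an irregular $B$ we keep only the first term, so that all row and column sums are at most one.

By Birkhoff's theorem, there is a random matching of the positions of $B$ into the bins that matches $j$ to $\beta$ with probability $q_B(j,\beta)$. If $B$ is regular, every position is matched.

**Sampling relations.** Put $\tau:=1/(4t^2)$. Independently for each $B\in\mathcal F$, take a Poisson number of copies of $B$ with mean $\tau\mu_B$. Distribute the entries of each copy into the bins by an independent random matching as above.

Let $N_{\beta,e}$ count the occurrences of $e$ in bin $\beta$. Each copy contributes at most one entry to each bin. Hence, for a fixed bin $\beta$, the variables $N_{\beta,e}$ with $e\in E$ are independent and Poisson. Their means are
$$\nu_{\beta,e}=\tau\sum_{B\in\mathcal F}\mu_B\sum_{j:B_j=e}q_B(j,\beta).$$
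By (1),
$$\sum_\beta\nu_{\beta,e}\le\tau\quad\text{for all }e,\qquad\sum_{\beta,e}\nu_{\beta,e}\le\tau hL.\tag{4}$$
If $\beta$ has scale $s$, then $\nu_{\beta,e}=0$ for $e\notin K_s$. Moreover,
$$\nu_{\beta,e}\ge\frac{\tau}{4t\sigma}\,a(p^s)_e=t^3a(p^s)_e\quad\text{for all }e.\tag{5}$$

**Turning bins into sets.** Replace each bin $\beta$ by $t$ sets $S_{\beta,1},\dots,S_{\beta,t}$. Independently for each $e$, put $e$ into $\min\{N_{\beta,e},t\}$ of these sets, chosen uniformly at random. Each $S_{\beta,i}$ is then $\pi_\beta$-random, where
$$\frac{\nu_{\beta,e}}{2t}\le\pi_{\beta,e}=\frac{\mathbb E\min\{N_{\beta,e},t\}}t\le\frac{\nu_{\beta,e}}t .$$
If $\beta$ has scale $s$, then $\pi_\beta$ is supported on $K_s$. By (4), (5), and Lemma 10, the hypotheses of Lemma 7 hold for $\pi=\pi_\beta$ and $a=t\,a(p^s)$.

**Moving the sets apart.** By (4), every $e$ satisfies $\sum_{\beta}\sum_{i=1}^t4t^2\pi_{\beta,e}\le1$. So we can choose *pairwise disjoint* sets $U_{\beta,i}\subseteq E$, independently of everything so far, by placing each $e$ independently into at most one of them. We choose $U_{\beta,i}$ with probability $4t^2\pi_{\beta,e}$. Each pair $(S_{\beta,i},U_{\beta,i})$ then has the distribution required in Lemma 7.

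Consider four events, with probabilities bounded using (2) and (4).

- No relation is sampled. This has probability at most $e^{-\tau h/2}\le e^{-1}$.
- An irregular relation is sampled. This has probability at most $\tau t2^{-t}h\le\frac1{16}$.
- Some $N_{\beta,e}$ exceeds $t$. This has probability at most $\sum_{\beta,e}\nu_{\beta,e}^{t+1}/(t+1)!\le2^{-t}\tau hL\le\frac1{16}$.
- Some $U_{\beta,i}$ has no subset with sum $w(S_{\beta,i})$. By Lemma 7, this has probability at most $(2t+1)2^{-t}\tau hL\le\frac1{16}$.

With positive probability none of them occurs. In that case the sets $S_{\beta,i}$ together contain exactly the entries of the sampled relations, counted with multiplicity. Therefore $\sum_{\beta,i}w(S_{\beta,i})=(0,k)$ for some $k\ge1$.

Choose $S'_{\beta,i}\subseteq U_{\beta,i}$ with $w(S'_{\beta,i})=w(S_{\beta,i})$. These sets are disjoint, so their union is a subset of $E$ with sum $(0,k)$. It has $k\ge1$ elements, and its columns sum to zero. Counting the copies of each index in this subset gives the vector $y$. ∎

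## 6 Lower bound examples.

*Proof of Theorem 3, Part 1.* This is a scaled version of a familiar construction; compare Lovász's example in [14, Section 17.2]. Take nonnegative variables $p_1,\dots,p_{m-1}$, $q_1,\dots,q_{m-1}$, and $y$, where only the $p_i$ are required to be integers. Maximize $y$ subject to
$$p_i+q_i=1-\varepsilon\quad(i\in[m-1]),\qquad y=\Delta\sum_ip_i .$$
A basis contains at least one of $p_i,q_i$ for each $i$. If it contains $y$, its determinant is $\pm1$. Otherwise it contains both $p_i$ and $q_i$ for exactly one $i$, and its determinant is $\pm\Delta$.

The unique optimum of LP has $y=(1-\varepsilon)(m-1)\Delta$. The only feasible point of MIP has $y=0$. ∎

*Proof of Theorem 3, Part 2.* Take nonnegative integer variables $p_1,\dots,p_m$, $q_1,\dots,q_{m-1}$, and $y$, with upper bounds $p_1\le0$ and $p_j\le1$ for $j\ge2$. Maximize $y$ subject to
$$p_j+p_{j+1}=2q_j\quad(j\in[m-1]),\qquad y=\sum_jp_j .$$
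In an integer solution all $p_j$ have the same parity, so the origin is the only one. The unique optimum of LP has $p=(0,1,\dots,1)$ and $y=m-1$. Every column has Euclidean length at most $2$, so $\Delta\le2^m$ by Hadamard's inequality.

It remains to check that $\kappa\le2$. A kernel vector is determined by the numbers $\tilde p_j:=(-1)^jp_j$, and $q_j=0$ means $\tilde p_j=\tilde p_{j+1}$. Given a circuit, impose those conditions $p_j=0$ and $q_j=0$ that it satisfies. The resulting subspace of the kernel is spanned by vectors whose $\tilde p$-parts are indicators of disjoint intervals. Each of these has $y\in\{0,\pm1\}$.

This subspace is the line through the circuit, or becomes that line after imposing $y=0$. So there are at most two intervals, and the circuit is proportional to a kernel vector with $p\in\{0,\pm1\}^m$ and $y\in\{0,\pm1\}$. Twice this vector is integral and has entries of absolute value at most $2$. ∎
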